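\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\proof}{{\sc Proof.} \quad}
\newcommand{\qed}{{}\hfill ////\par\bigskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{{\rm dist}}

\begin{document}
\title{Convergence and non-convergence of ground states of the $p$-Laplacian as $p\to\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The first Dirichlet eigenfunction of the $p$-Laplacian need not converge as $p\to\infty$, even in a smooth star-shaped domain which contains a single largest ball. Variational $\infty$-ground states are thus not unique, and a conjecture of da Silva, Rossi, and Salort is false. For the positive solutions to $-\Delta_p u=\lambda u^{q-1}$ with $q\le p$ and $q/p\to1$, convergence is shown to hold in every bounded domain if and only if $(p-q)/\log p\to\infty$. The limit is then the maximal $\infty$-ground state.
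\end{abstract}

\section{Introduction}

We study the behaviour as $p\to\infty$ of the positive solution to
\begin{equation}\label{P}
\left\{\begin{array}{rcll}
-\Delta_p u&=&\lambda\,u^{q-1}&\quad\mbox{in }\Omega,\\[1mm]
u&=&0&\quad\mbox{on }\partial\Omega,\\[1mm]
\max u&=&1,&
\end{array}\right.
\end{equation}
where $\Omega$ is a bounded domain of $\R^N$, $N\ge2$, and $\Delta_pu={\rm div}(|\nabla u|^{p-2}\nabla u)$. The exponent $q=q(p)$ is assumed to satisfy
\begin{equation}\label{q}
1<q\le p\qquad\mbox{and}\qquad\lim_{p\to\infty}\frac qp=1 .
\end{equation}
Problem (\ref{P}) has exactly one positive solution $(\lambda_p,u_p)$, and $u_p$ minimizes $\|\nabla u\|_p/\|u\|_q$ in $W^{1,p}_0(\Omega)$, see \cite{Li90} for $q=p$ and \cite{DS87} or Lemma~\ref{picone} below for $q<p$. The main case is $q=p$, in which $u_p$ is the first eigenfunction. We set $d:=\dist(\cdot,\R^N\setminus\Omega)$ and assume throughout, after a dilation, that
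\begin{equation}\label{inr}
\max d=1 .
\end{equation}
The set $M(\Omega):=\{d=1\}$ of the centres of the largest inscribed balls is called the high ridge.

It has been known since \cite{FIN99,JLM99} that the first eigenfunctions are relatively compact in $\mathcal C(\bar\Omega)$ as $p\to\infty$, and that their cluster points are positive viscosity solutions to
\begin{equation}\label{E}
\min\{|\nabla U|-U,\,-\Delta_\infty U\}=0\ \mbox{ in }\Omega,\qquad U=0\ \mbox{ on }\partial\Omega,
\end{equation}
where $\Delta_\infty U:=\langle D^2U\,\nabla U,\nabla U\rangle$. Positive solutions to (\ref{E}) are called $\infty$-ground states, and the cluster points of the first eigenfunctions are the \emph{variational} ones. Up to a factor, there is only one $\infty$-ground state when $d$ solves (\ref{E}) and $M(\Omega)$ is connected \cite{Yu07}. Hynd, Smart, and Yu \cite{HSY13} found a symmetric dumbbell with several $\infty$-ground states, and also pointed out the sensitivity of $u_p$ for large $p$. However, their additional solutions are not symmetric, hence not variational. Whether the variational $\infty$-ground state is unique, that is, whether the whole family $(u_p)$ converges, has remained open, see \cite[Remark~2.6]{BBT}. Da Silva, Rossi, and Salort \cite{DRS19} proved that there is a largest $\infty$-ground state with maximum one, and conjectured that $u_p$ always converges to it. Our first result answers the question in the negative.

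\begin{theo}\label{th1}
Let $N\ge2$ and $q=p$. There is a bounded star-shaped domain $\Omega\subset\R^N$ of class $\mathcal C^\infty$, whose high ridge is a single point, such that
$$\liminf_{p\to\infty}u_p(z)<\limsup_{p\to\infty}u_p(z)$$
for some $z\in\Omega$. This domain has uncountably many variational $\infty$-ground states with maximum one.
\end{theo}

\begin{rem}
The normalization plays no role, since $\|u_p\|_p\to1$. Theorem~\ref{th1} also shows that an $\infty$-ground state is not determined by its values on the high ridge. Our domain is not convex, and we make no claim about convex domains.
\end{rem}

One may then ask how far $q$ must lie below $p$ for convergence to be restored. If $q/p\to\ell<1$, the limit equation has a comparison principle and convergence holds \cite{CP07}. Letting afterwards $\ell\nearrow1$ gives the maximal $\infty$-ground state \cite{DRS19}. Under (\ref{q}), on the other hand, the limit equation is (\ref{E}) itself, and its solutions are not unique.

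Barles, Lauren\c cot, and Stinner \cite{BLS10} met a difficulty of this kind for the large time behaviour of a diffusive Hamilton-Jacobi equation with a continuum of steady states. They used the half-relaxed limits $u_*\le u^*$ of \cite{BP88}. Their source term having a lower homogeneity than the diffusion, $\Lambda u_*$ is a strict supersolution for $\Lambda>1$ away from its top, and $u^*\le u_*$ follows once the heights of the two tops are known to agree. We follow this idea. Since (\ref{E}) is homogeneous, the strictness is lost in the limit and has to be used at finite $p$, where
\begin{equation}\label{strict}
-\Delta_p(\Lambda u_p)=\Lambda^{p-q}\,\lambda_p\,(\Lambda u_p)^{q-1},\qquad \Lambda>0 .
\end{equation}
We show that comparing $u_p$ directly with a subsolution to (\ref{E}) costs only a power of $p$, which the factor $\Lambda^{p-q}$ absorbs when $p-q\gg\log p$. When it does not, the height of a top may oscillate. This gives the exact threshold.

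\begin{theo}\label{th2}
Assume (\ref{q}).
\begin{itemize}
\item[(i)] If
\begin{equation}\label{gap}
\lim_{p\to\infty}\frac{p-q}{\log p}=\infty,
\end{equation}
then, for every bounded domain $\Omega$, $u_p$ converges in $\mathcal C(\bar\Omega)$ to the largest $\infty$-ground state with maximum one.
\item[(ii)] If (\ref{gap}) fails, then for every integer $k\ge1$ there is a bounded star-shaped domain of class $\mathcal C^k$ in which $u_p$ does not converge.
\end{itemize}
\end{theo}

We end with some notation. The unit sphere is $S$, the first vector of the canonical basis is $e_1$, and $B(x,r)$ is an open ball. For a domain $D$ other than $\Omega$ we write $\lambda_p(D)$, $u_p^D$, and $d_D$. We always take $p$ so large that $p>2N$ and $q\ge p/2$. Functions of $W^{1,p}_0(D)$ are then continuous, and we extend them by zero. The positive constants $c$ and $C$ may vary from line to line and, unless stated otherwise, do not depend on $p$. Finally, a continuous function $U$ is a viscosity subsolution to the equation in (\ref{E}) if, whenever $\phi\in\mathcal C^2$ touches $U$ from above at $x\in\Omega$,
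\begin{equation}\label{sub}
|\nabla\phi(x)|\le U(x)\qquad\mbox{or}\qquad\Delta_\infty\phi(x)\ge0 .
\end{equation}

\section{Some properties of solutions to (\ref{P})}

We first recall a classical inequality \cite{DS87,Li90} in the form needed below.

\begin{lem}\label{picone}
Let $D$ be a bounded open set and let $v,w\in W^{1,p}(D)\cap\mathcal C(\bar D)$ satisfy $v\ge0$ and $w>0$ in $D$, and $v\le w$ on $\partial D$. Assume that $h_1:=-\Delta_pv$ and $h_2:=-\Delta_pw$ are bounded and non-negative. Then
\begin{equation}\label{ds}
\int_{\{v>w\}}\frac{h_2}{w^{p-1}}\,(v^p-w^p)\le\int_{\{v>w\}}\frac{h_1}{v^{p-1}}\,(v^p-w^p)<\infty .
\end{equation}
In particular, if $h_1\le\mu_1v^{m-1}$ and $h_2\ge\mu_2w^{m-1}$ with $0\le\mu_1<\mu_2$ and $1<m\le p$, then $v\le w$ in $D$.
\end{lem}

\proof Put $v_\eps:=v+\eps$ and $w_\eps:=w+\eps$. We test the two equations with $(v_\eps^p-w_\eps^p)_+v_\eps^{1-p}$ and $(v_\eps^p-w_\eps^p)_+w_\eps^{1-p}$, which belong to $W_0^{1,p}(D)$, and subtract. Young's inequality gives
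$$|\nabla v|^{p-2}\nabla v\cdot\nabla\left(w_\eps^pv_\eps^{1-p}\right)\le|\nabla w|^p,$$
and the same holds with $v$ and $w$ exchanged. We obtain (\ref{ds}) for $v_\eps$ and $w_\eps$, and let $\eps\to0$, using Fatou's lemma on the left and dominated convergence on the right. Under the last assumptions, $h_2w^{1-p}>h_1v^{1-p}$ in the open set $\{v>w\}$, which must therefore be empty. \qed

Next, we need Morrey's inequality with a constant whose $p$-th power grows only polynomially.

\begin{lem}\label{morrey}
Let $v\in W^{1,p}(\R^N)$ and $x,y\in\R^N$. With $C=C(N)$ we have
\begin{equation}\label{ray}
|v(x)-v(x+\ell\omega)|^p\le C\,\ell^{p-N}\int_0^\infty|\nabla v(x+r\omega)|^p\,r^{N-1}\,{\rm d}r
\end{equation}
for a.e. $\omega\in S$ and all $\ell>0$, and
\begin{equation}\label{mor}
|v(x)-v(y)|^p\le C\,p^N\,|x-y|^{p-N}\,\|\nabla v\|_p^p .
\end{equation}
\end{lem}

\proof H\"older's inequality gives (\ref{ray}) with the constant $((p-1)/(p-N))^{p-1}\le e^{2N}$. Integrating, we get $\int_{B(x,R)}|v(x)-v|^p\le CR^p\|\nabla v\|_p^p$, and likewise at $y$. For $R=(1/2+1/p)|x-y|$, the set $B(x,R)\cap B(y,R)$ contains a ball of radius $|x-y|/p$. The triangle inequality in $L^p$ of this ball yields (\ref{mor}), because $(2R)^p\le e^2|x-y|^p$. \qed

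\begin{prop}\label{basic}
Assume (\ref{q}) and (\ref{inr}). Then
\begin{equation}\label{poinc}
\lambda_p\,\|\psi\|_p^p\le\|\nabla\psi\|_p^p\quad\mbox{for }\psi\in W^{1,p}_0(\Omega),
\end{equation}
\begin{equation}\label{poly}
c\,p^{-N}\le\lambda_p\le C\,p^N .
\end{equation}
The family $(u_p)$ is equicontinuous. Each of its cluster points $U$ as $p\to\infty$ is a $1$-Lipschitz $\infty$-ground state, satisfies $U\le d$, and equals $1$ at some point of $M(\Omega)$. Moreover,
\begin{equation}\label{cone}
U(y)\ge U(x)\left(1-\frac{|y-x|}R\right)\ \mbox{ if }y\in B(x,R)\subset\Omega,\qquad|\nabla\log U|\le\frac1d\ \mbox{ a.e. in }\Omega .
\end{equation}
\end{prop}

\proof As $u_p\le1$, we have $-\Delta_pu_p\ge\lambda_pu_p^{p-1}$. If $\lambda_p$ exceeded the first eigenvalue, Lemma~\ref{picone} would show that every positive multiple of the first eigenfunction lies below $u_p$. This proves (\ref{poinc}). The choice $\psi=(1-|\cdot-z|)_+$ with $z\in M(\Omega)$, for which $\|\psi\|_p^p\ge cp^{-N}$, gives the upper bound in (\ref{poly}). Since $\|\nabla u_p\|_p^p\le\lambda_p|\Omega|$, the lower bound follows from (\ref{mor}), applied to a maximum point of $u_p$ and a nearest boundary point. We also obtain
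$$|u_p(x)-u_p(y)|\le\left(Cp^{2N}\right)^{1/p}|x-y|^{1-N/p}.$$
Thus $(u_p)$ is equicontinuous and $U$ is $1$-Lipschitz, with $U\le d$ and $\max U=1$.

The passage to the limit is that of \cite{JLM99}. Weak solutions to (\ref{P}) are viscosity solutions. Hence, if $\phi$ touches $U$ strictly from above at $x$, there are points $x_p\to x$, along a subsequence, at which
$$-|\nabla\phi|^{p-4}\left(|\nabla\phi|^2\Delta\phi+(p-2)\Delta_\infty\phi\right)\le\lambda_pu_p^{q-1}.$$
The $p$-th root of the right-hand side tends to $U(x)$ by (\ref{q}) and (\ref{poly}), and (\ref{sub}) follows. For a test function from below, the reverse inequality gives $\Delta_\infty\phi(x)\le0$ and $|\nabla\phi(x)|\ge U(x)$. In particular, $U$ is non-negative and $\infty$-superharmonic, and the first inequality in (\ref{cone}) is the comparison with cones \cite{CEG01}. It implies the positivity of $U$ and the second inequality. \qed

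\section{Domains with oscillating ground states}

In this section we prove Theorem~\ref{th1} and Theorem~\ref{th2}~(ii). Let us begin with a formal description for $q=p$. If a chamber is wrapped around a unit ball, one expects its first eigenvalue to be of order $p^N$ times the area of the set where the wall is within $1/p$ of the ball. Two such chambers, joined by a neck of width $\rho$, compete for the eigenfunction, and the one with the larger eigenvalue only receives a height of order $\rho$. Arbitrarily small changes of the walls decide the outcome for large $p$, so the outcome can be made to alternate. A similar alternation of scales underlies the non-convergence of Gibbs measures at zero temperature \cite{vER07,CH10}.

To reduce the high ridge to one point, we make a dent in the second ball close to the neck. The eigenvalue of the second chamber becomes exponentially large. Near the dent, however, the eigenfunction is supported by the first chamber, with a slope that does not depend on $\rho$. Up to a fixed height, the second chamber therefore behaves as if the dent were absent.

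\bigskip

We now give the proofs. Fix a finite set $\Xi\subset S$ such that
$$|\xi\pm e_1|\ge\frac14\ \mbox{ for }\xi\in\Xi,\qquad\max_{\xi\in\Xi}\,\omega\cdot\xi\ge\frac34\ \mbox{ for }\omega\in S .$$
For $|h|\le1/2$, choose $\xi\in\Xi$ with $h\cdot\xi\ge3|h|/4$. If $\omega\in S$ and $|\omega-\xi|\le1/4$, then $h\cdot\omega\ge|h|/2$, whence
\begin{equation}\label{net}
|\omega-h|\le1-\frac{|h|}4 .
\end{equation}
Consequently, a domain $D$ with $B(z,1)\subset D\subset B(z,5/4)\setminus(z+\Xi)$ satisfies (\ref{inr}) and $M(D)=\{z\}$.

The first two lemmas estimate $\lambda_p$ for a tight and for a loose chamber.

\begin{lem}\label{tight}
Let $D$ be a bounded domain satisfying (\ref{inr}) with $M(D)=\{z\}$. Assume that, for some $\delta\in(0,1/4]$, $D$ does not meet the union of caps
$$\Sigma(z,\delta):=\{z+\omega\ :\ \omega\in S,\ \dist(\omega,\Xi)\le\delta\}.$$
Then $\lambda_p(D)\ge c\,p^N$.
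\end{lem}

\proof Put $u:=u_p^D$ and $E:=\|\nabla u\|_p^p$. Let $x=z+h$ with $|h|\le1/2$. Each cap is seen from $x$ under a solid angle which is bounded from below, and $u$ vanishes on it. Integrating (\ref{ray}) over the directions pointing to the cap selected in (\ref{net}), we find $u(x)^p\le C(1-|h|/4)^{p-N}E$. Outside $B(z,1/2)$ we have $d_D\le1-c$, so that $u^p\le Cp^N(1-c)^{p-N}E$ by (\ref{mor}). Altogether,
$$u(x)^p\le C_1E\,e^{-cp|x-z|},\qquad x\in D .$$
Since $\max u=1$, we have $C_1E\ge1$, and thus $u(x)^q\le C_1Ee^{-cq|x-z|}$. We conclude that $E=\lambda_p(D)\int u^q\le C\lambda_p(D)\,E\,q^{-N}$. \qed

For $\delta\in(0,1)$ and $t\in(0,1/4]$ we set $\gamma(\omega):=(\dist(\omega,\Xi)-\delta)_+^2\le1$ and
$$G(z,\delta,t):=\{z+r\omega\ :\ \omega\in S,\ 0\le r<1+t\gamma(\omega)\}.$$
This domain satisfies (\ref{inr}) and its high ridge is $\{z\}$.

\begin{lem}\label{loose}
If $D$ satisfies (\ref{inr}) and contains $G(z,\delta,t)$, then
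$$\lambda_p(D)\le C\,p^N\left(\delta^{N-1}+(1+t\delta^2)^{-p/2}\right),$$
where $C$ depends only on $N$ and $\Xi$.
\end{lem}

\proof Let $\psi(z+r\omega):=(1-r/(1+t\gamma(\omega)))_+$. Then $\psi\ge(1-r)_+$, so that $\|\psi\|_p^p\ge cp^{-N}$. As $|\nabla\gamma|^2\le4\gamma$,
$$|\nabla\psi|^2\le\frac{1+4t^2\gamma}{(1+t\gamma)^2}\le\frac1{1+t\gamma}.$$
The set $\{\gamma\le\delta^2\}\subset S$ has measure at most $C\delta^{N-1}$, and the claim follows from (\ref{poinc}). \qed

We next define the domains. Let
$$c_0:=\frac{e^{-25}}{48},\qquad\rho:=\frac{c_0}{800},\qquad B_\pm:=B(\pm e_1,1)=\{r\omega\ :\ \omega\in S,\ 0<r<\pm2\omega_1\}.$$
A \emph{profile} is a function $f\in\mathcal C^\infty([-1,1])$ such that
$$f(\tau)=2|\tau|\ \mbox{ for }|\tau|\ge\rho,\qquad\rho\le f(\tau)\le2\rho\ \mbox{ for }|\tau|\le\rho,\qquad f(\tau)\ge2|\tau|\ \mbox{ for }\tau\le0 .$$
We fix a \emph{plain} profile, for which $f(\tau)\ge2|\tau|$ everywhere, and a \emph{dented} one, for which $f(3\rho/4)=\rho$. Put
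$$P_\pm:=\pm e_1+\Xi\subset\partial B_\pm,\qquad\Theta_\pm:=\{x/|x|\ :\ x\in P_\pm\}\subset\{\pm\omega_1\ge1/8\}.$$
For $1\le k\le\infty$, let $X_k$ be the closure in $\mathcal C^k(S)$ of the set of smooth functions $g:S\to[0,\rho/4]$ which vanish near $\Theta_+\cup\Theta_-$. It is convex, and it is a complete metric space. For $g\in X_k$, the set
$$\Omega_g:=\{r\omega\ :\ \omega\in S,\ 0\le r<f(\omega_1)+g(\omega)\}$$
is a star-shaped domain of class $\mathcal C^k$.

Let $\mathcal G_\pm$ be the set of those $g\in X_k$ which vanish near $\Theta_\mp$, are positive on $\{\pm\omega_1\ge0\}\setminus\Theta_\pm$ and, if $k<\infty$, are bounded from below there by a positive multiple of $\dist(\cdot,\Theta_\pm)^{2k}$. Thus $\mathcal G_+$ corresponds to a loose right chamber and a tight left one.

\emph{Both $\mathcal G_+$ and $\mathcal G_-$ are dense in $X_k$.} Indeed, $\mathcal G_\pm$ contains a smooth function $g_0$ which, near each $\theta\in\Theta_\pm$, is a multiple of $|\omega-\theta|^{2k}$, or of $\exp(-|\omega-\theta|^{-2})$ if $k=\infty$. Cutting off near $\Theta_\pm$ shows that such a function lies in $X_k$. If $g\in X_k$ vanishes near $\Theta_+\cup\Theta_-$, then $(1-\tau)g+\tau g_0\in\mathcal G_\pm$ for all $\tau\in(0,1)$.

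\begin{lem}\label{geom}
Let $g\in X_k$ and $\Omega=\Omega_g$.
\begin{itemize}
\item[(a)] The domain $\Omega$ satisfies (\ref{inr}). Its high ridge is $\{-e_1,e_1\}$ for the plain profile and $\{-e_1\}$ for the dented one. Furthermore,
\begin{gather}
\Omega\cap\{\pm x_1\ge0\}\subset B(\pm e_1,5/4),\qquad\bar\Omega\cap\{x_1=0\}\subset B(0,3\rho),\label{out}\\
B(0,\rho)\cup B(e_1,1-2\rho^2)\cup\left(B_+\setminus B(0,2\rho)\right)\subset\Omega .\label{in}
\end{gather}
\item[(b)] Let $g\in\mathcal G_\pm$. Put $\Omega':=\Omega\cup B(0,3\rho)$ if the sign is $+$ and the profile is dented, and $\Omega':=\Omega$ otherwise. For each $\delta\in(0,1)$ there is $t(\delta)\in(0,1/4]$ such that $G(\pm e_1,\delta,t)\subset\Omega'$ for $t\le t(\delta)$. If $k<\infty$, one can take $t(\delta)=c\,\delta^{2k}$.
\end{itemize}
\end{lem}

\proof (a) The bound $f(\omega_1)+g(\omega)<2|\omega_1|+3\rho$ gives (\ref{out}). A point $x=r\omega$ of $B_+\setminus\Omega$ has $\omega_1<\rho$ and $r<2\rho$, so that $1-|x-e_1|\le x_1<2\rho^2$. Together with $f\ge\rho$, this gives (\ref{in}).

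Assume that $B(x,1)\subset\Omega$ with, say, $x_1\ge0$. The second inclusion in (\ref{out}) forces $x_1>9/10$. The first one, applied to $B(x,9/10)$, then gives $|x-e_1|\le1/2$. Since $P_+\subset\partial\Omega$, (\ref{net}) shows that $x=e_1$. It remains to note that $B_-\subset\Omega$ for both profiles, while $B_+\subset\Omega$ only for the plain one: for the dented profile, $f+g\le5\rho/4<2\omega_1$ when $\omega_1=3\rho/4$.

(b) The open set $\Omega'$ contains $\bar B_\pm\setminus P_\pm$, and every $x\in G(\pm e_1,\delta,t)\setminus B_\pm$ satisfies
$$1\le|x\mp e_1|\le1+t\qquad\mbox{and}\qquad\dist(x,P_\pm)\ge\delta .$$
The existence of $t(\delta)$ follows by compactness. For the same reason, the last assertion only concerns the points $x=r\omega$ in a small fixed neighbourhood of some $\zeta\in P_\pm$. There we have
$$0\le r-2|\omega_1|=\frac{|x\mp e_1|^2-1}r\le Ct,\qquad\delta\le|x-\zeta|\le Ct+4\left|\omega-\frac\zeta{|\zeta|}\right| .$$
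If $t\le c\delta^{2k}$ with $c$ small, we deduce that $|\omega-\zeta/|\zeta||\ge\delta/8$ and then that $g(\omega)>Ct$. Hence $x\in\Omega$. \qed

We now show that the solution is low in a tight chamber.

\begin{lem}\label{low}
Let $\Omega=\Omega_g$ with $g\in\mathcal G_-$, for either profile. Let $p\to\infty$ in a set $\mathcal P$, and assume one of the following:
\begin{itemize}
\item[(a)] $q=p$ and $\vartheta=200\rho$;
\item[(b)] $k<\infty$, $p-q\le L\log p$ for $p\in\mathcal P$, and $\vartheta\in[200\rho,1)$ satisfies $L\log(1/\vartheta)<\alpha:=(N-1)/(2k+3)$.
\end{itemize}
Then $u_p\le\vartheta$ in $\Omega_+:=\Omega\cap\{x_1>0\}$ for all large $p\in\mathcal P$. For the plain profile and $g\in\mathcal G_+$, the same holds in $\Omega\cap\{x_1<0\}$.
\end{lem}

\proof By Lemma~\ref{loose} and Lemma~\ref{geom}~(b), $\lambda_p=o(p^N)$. If $k<\infty$, the choice $\delta=p^{-1/(2k+3)}$ improves this to $\lambda_p\le Cp^{N-\alpha}$.

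Since $g$ vanishes near $\Theta_+$, there is $\delta_0\in(0,1/20]$ with $\Sigma(e_1,\delta_0)\subset\partial\Omega$. The domain
$$D:=B(e_1,5/4)\setminus\Sigma(e_1,\delta_0)$$
contains $\Omega_+$ and $B(0,1/5)$, and $M(D)=\{e_1\}$. Lemma~\ref{tight} gives $\lambda_p(D)\ge cp^N$. In both cases (a) and (b) we thus have
\begin{equation}\label{order}
\vartheta^{p-q}\lambda_p(D)>\lambda_p\qquad\mbox{for large }p\in\mathcal P .
\end{equation}

A cluster point $U$ of $(u_p^D)$ is $1$-Lipschitz with $U(e_1)=1$, so that $U(e_1/20)\ge1/20$. By (\ref{cone}) in the ball $B(e_1/20,3/20)$, we get $U\ge1/60$ in $B(0,1/20)$. On the other hand, $d\le3\rho$ on $\bar\Omega\cap\{x_1=0\}$ by (\ref{out}). Since $\vartheta/60>3\rho$, Proposition~\ref{basic} shows that $u_p\le\vartheta u_p^D$ on this set for large $p$. On the rest of $\partial\Omega_+$ we have $u_p=0$. Owing to (\ref{strict}) and (\ref{order}), Lemma~\ref{picone} yields $u_p\le\vartheta u_p^D\le\vartheta$ in $\Omega_+$. For the plain profile, the roles of the two chambers can be exchanged. \qed

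In the opposite configuration the solution is high in the right chamber, in spite of the dent.

\begin{lem}\label{high}
Let $q=p$ and $\Omega=\Omega_g$, with the dented profile and $g\in\mathcal G_+$. Then $\liminf_{p\to\infty}u_p(e_1)\ge c_0/2$.
\end{lem}

\proof Let $U$ be a cluster point of $(u_p)$. We first claim that
\begin{equation}\label{shield}
U(x)\ge c_0\,(1-|x-e_1|)\qquad\mbox{for }x\in B_+\cap\partial B(0,4\rho).
\end{equation}
Since $M(\Omega)=\{-e_1\}$, we have $U(-e_1)=1$ and thus $U(-\rho e_1/4)\ge\rho/4$. By (\ref{cone}) in $B(-\rho e_1/4,3\rho/4)$, it follows that $U(\rho e_1/4)\ge\rho/12$. The closed ball $Q:=\bar B(e_1,1-\rho/4)$ contains $\rho e_1/4$, and $d\ge\rho/5$ on $Q$ by (\ref{in}). The second inequality in (\ref{cone}) therefore gives
$$U(y)\ge\frac{e^{-25}}{12}\,\rho=4c_0\rho\qquad\mbox{for }y\in Q,\ |y|\le\frac{17}4\rho .$$
This proves (\ref{shield}) if $x\in Q$, as $1-|x-e_1|\le|x|=4\rho$. If $x\notin Q$, let $y$ be the point of $Q$ closest to $x$. Then $B(y,\rho/4)\subset B_+\setminus B(0,2\rho)\subset\Omega$, and (\ref{cone}) gives $U(x)\ge4U(y)(1-|x-e_1|)/\rho$. The claim follows.

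Lemma~\ref{tight} applies to $\Omega$ with $z=-e_1$, so that $\lambda_p\ge cp^N$. By Lemma~\ref{loose} we may fix $\delta$ so small that, for each $t\in(0,1/4]$, the domain $G:=G(e_1,\delta,t)$ satisfies
\begin{equation}\label{order2}
\lambda_p(G)<\lambda_p\qquad\mbox{for large }p .
\end{equation}
The cluster points of $(u_p)$ form a compact family of positive functions, and $\bar B_+\cap\partial B(0,4\rho)$ is a compact subset of $\Omega$. Hence there is $c_1>0$ such that, for all small $t$, every cluster point satisfies $U\ge c_1$ on $\Gamma:=\bar G\cap\partial B(0,4\rho)$. We fix such a $t$ with $t\le\min\{c_1,t(\delta)\}$. Since $d_G(x)\le(1-|x-e_1|)_++t$, we infer from (\ref{shield}) that
$$U(x)\ge\frac{c_0}2\,(1-|x-e_1|)_++\frac{c_1}2\ge\frac{c_0}2\,d_G(x)+\frac{c_1}4,\qquad x\in\Gamma .$$
By Proposition~\ref{basic}, applied to $\Omega$ and to $G$, we thus have $(c_0/2)u_p^G\le u_p$ on $\Gamma$ for large $p$.

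The open set $G\setminus\bar B(0,4\rho)$ is contained in $\Omega$ by Lemma~\ref{geom}~(b), and its boundary lies in $\Gamma\cup\partial G$. Lemma~\ref{picone} and (\ref{order2}) give $(c_0/2)u_p^G\le u_p$ in this set. Finally, $u_p^G(e_1)\to1$ because $M(G)=\{e_1\}$. \qed

The two behaviours are combined in a single domain by a category argument.

\begin{lem}\label{baire}
Fix a profile, $k$, and two numbers $\vartheta<\vartheta'$, and let $p\to\infty$ in a set $\mathcal P$. Put $J_p(g):=u_p^{\Omega_g}(e_1)$. Assume that $\limsup J_p\le\vartheta$ on $\mathcal G_-$ and $\liminf J_p\ge\vartheta'$ on $\mathcal G_+$. Then, for all $g$ in a dense $G_\delta$ subset of $X_k$,
$$\liminf J_p(g)\le\vartheta<\vartheta'\le\limsup J_p(g).$$
\end{lem}

\proof For fixed $p$, the map $J_p$ is continuous on $X_k$. Indeed, if $g_n\to g$, there are $t_n\to1$ with $t_n^{-1}\Omega_g\subset\Omega_{g_n}\subset t_n\Omega_g$. The functions $u_p^{\Omega_{g_n}}(t_n\,\cdot)$ then form a minimizing sequence for $\|\nabla u\|_p/\|u\|_q$ in $W^{1,p}_0(\Omega_g)$, and their maximum is one. By compactness and uniqueness, they converge uniformly to $u_p^{\Omega_g}$.

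For each $n\ge1$, the two sets
$$\bigcup_{p\in\mathcal P,\ p>n}\left\{J_p<\vartheta+\frac1n\right\}\qquad\mbox{and}\qquad\bigcup_{p\in\mathcal P,\ p>n}\left\{J_p>\vartheta'-\frac1n\right\}$$
are therefore open. They are dense, since they contain $\mathcal G_-$ and $\mathcal G_+$, respectively. Baire's theorem completes the proof. \qed

{\sc Proof of Theorem~\ref{th1}.}

We take the dented profile, $k=\infty$, and $z=e_1$. By Lemma~\ref{low}~(a) and Lemma~\ref{high}, Lemma~\ref{baire} applies with $\vartheta=200\rho=c_0/4$ and $\vartheta'=c_0/2$. It provides a smooth star-shaped domain $\Omega$ with $M(\Omega)=\{-e_1\}$ and
$$\liminf_{p\to\infty}u_p(e_1)\le\frac{c_0}4<\frac{c_0}2\le\limsup_{p\to\infty}u_p(e_1).$$

Moreover, $p\mapsto u_p(e_1)$ is continuous. Indeed, if $p_n\to p$, smooth test functions show that $\limsup\lambda_{p_n}\le\lambda_p$. By lower semicontinuity, any uniform limit $v$ of a subsequence of $(u_{p_n})$ satisfies $\|\nabla v\|_p^p\le\lambda_p\|v\|_p^p$. It is non-negative, vanishes on $\partial\Omega$, and has maximum one, so that $v=u_p$. Consequently, every number in $[c_0/4,c_0/2]$ is the value at $e_1$ of a variational $\infty$-ground state. \qed

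{\sc Proof of Theorem~\ref{th2}~(ii).}

Since (\ref{gap}) fails, there are $L>0$ and an unbounded set $\mathcal P$ on which $p-q\le L\log p$. We take the plain profile and fix $\vartheta<1$ as in Lemma~\ref{low}~(b). For $g\in\mathcal G_-$ we have $u_p(e_1)\le\vartheta$ for large $p\in\mathcal P$. For $g\in\mathcal G_+$ we have $u_p(-e_1)\le\vartheta$ for large $p\in\mathcal P$. As every cluster point equals one at $e_1$ or at $-e_1$, the latter forces $u_p(e_1)\to1$ along $\mathcal P$. We conclude by Lemma~\ref{baire} with $\vartheta'=1$. \qed

\section{Convergence to the maximal ground state}

From now on $\Omega$ is any bounded domain satisfying (\ref{inr}), and we assume (\ref{q}) and (\ref{gap}). By equicontinuity, the half-relaxed limits of $(u_p)$ reduce to
$$u_*(x):=\liminf_{p\to\infty}u_p(x),\qquad u^*(x):=\limsup_{p\to\infty}u_p(x),\qquad x\in\bar\Omega .$$
Let $\mathcal S$ be the set of the functions $U\in\mathcal C(\bar\Omega)$ which satisfy (\ref{sub}), vanish on $\partial\Omega$, and take their values in $[0,1]$.

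\begin{lem}\label{half}
We have $u^*\in\mathcal S$, and $U\le d$ for all $U\in\mathcal S$.
\end{lem}

\proof By Proposition~\ref{basic}, $u^*$ is the pointwise maximum of the cluster points of $(u_p)$, and it is $1$-Lipschitz. A test function touching $u^*$ from above also touches one of these cluster points from above, whence $u^*\in\mathcal S$.

Let $U\in\mathcal S$, $y\in\partial\Omega$, and $\Lambda>1$. For small $\eps>0$, the function $\phi(x):=\Lambda|x-y|-\eps|x-y|^2$ is non-negative and satisfies $|\nabla\phi|>1$ and $\Delta_\infty\phi<0$ in $\Omega$. By (\ref{sub}), $U-\phi$ has no maximum in $\Omega$, so that $U\le\phi$. Letting $\Lambda\searrow1$ gives $U\le d$. \qed

We fix $\Lambda>1$ and $s\in(0,1)$. In order to exclude small slopes, we add a constant to the source term, as in Jensen's auxiliary equations \cite{Je93}. Let $V=V_p\in W_0^{1,p}(\Omega)$ be a positive solution to
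\begin{equation}\label{V}
-\Delta_pV=\lambda_p\min\{V,1\}^{q-1}+s^{p-1}\qquad\mbox{in }\Omega .
\end{equation}
The right-hand side being bounded, one is obtained by minimizing the associated energy. By \cite{DiB83,To84}, $V$ has a locally H\"older continuous gradient. By Schauder theory, it is of class $\mathcal C^2$ near each point where $\nabla V\ne0$.

The strict supersolution $\Lambda u_p$ controls $V_p$.

\begin{lem}\label{aux}
For large $p$ we have $V_p\le\Lambda u_p+2s$ in $\Omega$.
\end{lem}

\proof By (\ref{V}), (\ref{poly}), and (\ref{mor}),
$$\|\nabla V\|_p^p\le Cp^N\|V\|_\infty\qquad\mbox{and}\qquad\|V\|_\infty^p\le Cp^N\|\nabla V\|_p^p .$$
Hence $\|\nabla V\|_p^p\le Cp^{2N}$, and $(V_p)$ is bounded and equicontinuous by (\ref{mor}). We apply (\ref{ds}) to $V$ and $w:=\Lambda u_p$. Using (\ref{strict}) and the inequality $w^{q-p}\ge V^{q-p}$ in $\{V>w\}$, we obtain
$$\left(\Lambda^{p-q}-1\right)\lambda_p\int_{\{V>w\}}V^q\left(1-\frac{w^p}{V^p}\right)\le s^{p-1}\int_\Omega V\le Cs^{p-1}.$$
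If the lemma failed along a sequence $p\to\infty$, equicontinuity would give balls of a fixed radius in which $V\ge w+3s/2$. The left-hand side would then be at least $cp^{-N}(3s/2)^q$, which is impossible since $q/p\to1$. \qed

We shall also use a radial barrier. Assume that $\bar B(x,r)\subset\Omega$ and $0<r_0\le r$, and that the right-hand side of (\ref{V}) is at least $\mu^{p-1}$ in $B(x,r_0)$. Comparing $V$ with the radial solution to $-\Delta_p\chi=\mu^{p-1}{\bf 1}_{B(x,r_0)}$, we find
\begin{equation}\label{rad}
V(x')\ge\min_{\partial B(x,r)}V+\mu\int_{|x'-x|}^r\left(\frac{\min\{\tau,r_0\}^N}{N\tau^{N-1}}\right)^{1/(p-1)}{\rm d}\tau,\qquad x'\in\bar B(x,r).
\end{equation}

The next lemma is the main step. We double the variables for the \emph{squares} of the two functions. This respects the homogeneity of (\ref{E}) and allows us to keep the penalization parameter fixed as $p\to\infty$.

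\begin{lem}\label{main}
Let $U\in\mathcal S$ and $\eta:=(\log p)/p$. For large $p$ we have $U^{1+\eta}\le\Lambda\,(V_p+\eta)$ in $\Omega$.
\end{lem}

\proof Fix $\eps>0$ such that $\eps+\Lambda^{-1/2}<1$, and define $K\ge0$ by
$$K^2:=\max_{x',y'\in\bar\Omega}\frac{U(x')^{2+2\eta}-\eps^{-2}|x'-y'|^2}{(V(y')+\eta)^2}.$$
It suffices to prove that $K\le\Lambda$ for large $p$. Assume for contradiction that $K>\Lambda$, and let $(x,y)$ be a maximum point. None of the largeness conditions on $p$ below depends on $K$, $x$, or $y$. With $A:=\eps U^{1+\eta}$ and $W:=\eps K(V+\eta)$ we have
\begin{equation}\label{touch}
A(x')^2\le W(y')^2+|x'-y'|^2,\qquad x',y'\in\bar\Omega,
\end{equation}
with equality at $(x,y)$. Put
$$a:=A(x),\qquad b:=W(y)\ge\eps\eta,\qquad r:=|x-y|,\qquad\mbox{so that}\quad a^2=b^2+r^2 .$$
By Lemma~\ref{half}, $a\le\eps d(x)\le\eps$. Therefore
\begin{equation}\label{first}
\bar B(x,r)\subset\Omega,\qquad r<\eps,\qquad V(y)+\eta<\frac1\Lambda .
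\end{equation}
Moreover, (\ref{touch}) with $x'=x$ shows that $V\ge V(y)$ in $\bar B(x,r)$.

\medskip
\emph{Step 1: the slope at $y$ is not small.} If $r=0$, then (\ref{touch}) gives $V(y')\ge V(y)-C_p|y'-y|^2$ near $y$. But (\ref{rad}) with $\mu=s$ gives $V(y)\ge\min_{\partial B(y,\tau)}V+c_p\tau^{p/(p-1)}$ for small $\tau$, where $C_p$ and $c_p>0$ do not depend on $\tau$. These bounds are incompatible for $p>2$.

Thus $r>0$, and we set $e:=(x-y)/r$. The function $y'\mapsto W(y')^2+|x-y'|^2$ has a minimum at $y$, so that
$$\nabla W(y)=\sigma e,\qquad\sigma:=\frac rb .$$
We use (\ref{rad}) with $r_0=r$ and $\mu=s$. Equality holds at $x'=y$, whence
\begin{equation}\label{slope}
|\nabla V(y)|\ge s\left(\frac rN\right)^{1/(p-1)}.
\end{equation}
Since $\sigma\ge\eps|\nabla V(y)|$ and $r=b\sigma\ge\eps\eta\sigma$, we get $\sigma^{p-2}\ge(\eps s)^{p-1}\eps\eta/N$. For large $p$, this implies $\sigma\ge\eps s/2$ and
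\begin{equation}\label{ra}
\frac ra=\frac\sigma{\sqrt{1+\sigma^2}}\ge\frac{\eps s}3 .
\end{equation}

\medskip
\emph{Step 2: a test function for $U$.} As $\nabla W(y)\neq0$, $W$ is of class $\mathcal C^2$ near $y$, and the minimum property gives $bD^2W(y)+\sigma^2e\otimes e+I\ge0$. The second derivatives of $W$ at $y$ in the directions orthogonal to $e$ are thus at least $-1/b$. Since $\Delta_pW(y)\le0$, we deduce that
\begin{equation}\label{Wee}
b\,\partial_e^2W(y)\le\frac{N-1}{p-1}.
\end{equation}
Let $\kappa:=b^2/a^2$ and, for small $h\in\R^N$,
$$\Phi(x+h):=\left(W(y+\kappa h)^2+|re+(1-\kappa)h|^2\right)^{1/2}.$$
By (\ref{touch}), $\Phi$ touches $A$ from above at $x$. Differentiating $\Phi^2$, we find $\nabla\Phi(x)=(r/a)\,e$ and
$$a\,\partial_e^2\Phi(x)+\frac{r^2}{a^2}=\kappa^2\,b\,\partial_e^2W(y)+\kappa^2\sigma^2+(1-\kappa)^2 .$$
Now $\kappa^2\sigma^2+(1-\kappa)^2=(b^2r^2+r^4)/a^4=r^2/a^2$. Hence $a\,\partial_e^2\Phi(x)\le(N-1)/(p-1)$ by (\ref{Wee}).

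The function $\phi:=(\Phi/\eps)^{1/(1+\eta)}$ touches $U$ from above at $x$, and $\Delta_\infty\phi(x)$ is a positive multiple of
$$a\,\partial_e^2\Phi(x)-\frac\eta{1+\eta}\,\frac{r^2}{a^2}.$$
By (\ref{ra}), this quantity is negative for large $p$, because $p\eta\to\infty$. According to (\ref{sub}) we must have $|\nabla\phi(x)|\le\phi(x)$, that is, $r\le(1+\eta)a^2$. As $a^2/r=r+b/\sigma$, this gives
\begin{equation}\label{long}
\ell:=r+\frac{V(y)+\eta}{|\nabla V(y)|}=\frac{a^2}r\ge1-\eta .
\end{equation}
In particular, $r=\ell\,(r/a)^2>1/p$ for large $p$ by (\ref{ra}), and then $|\nabla V(y)|\ge s/2$ by (\ref{slope}).

\medskip
\emph{Step 3: an upper bound for $\ell$.} Let $m$ be the minimum of $V$ in $\bar B(x,1/p)$ and
$$\nu:=\left(\frac{\lambda_p\min\{m,1\}^{q-1}}{Np^N}\right)^{1/(p-1)}.$$
We apply (\ref{rad}) with $r_0=1/p$ and $\mu^{p-1}=\lambda_p\min\{m,1\}^{q-1}$. Since $r<1$, the barrier has slope at least $\nu$ between the radii $1/p$ and $r$. Therefore
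\begin{equation}\label{nu}
|\nabla V(y)|\ge\nu\qquad\mbox{and}\qquad m\ge V(y)+\nu\left(r-\frac1p\right).
\end{equation}

If $m\ge\Lambda^{-1/2}$, then $\nu\ge(1-o(1))\Lambda^{-1/2}$ by (\ref{poly}). Hence (\ref{first}) gives $\ell\le\eps+\Lambda^{-1/2}+o(1)$, which contradicts (\ref{long}) by the choice of $\eps$.

If $m<\Lambda^{-1/2}$, set $T:=6+4/s$. Owing to (\ref{poly}) and (\ref{gap}), we have for large $p$
$$\frac m\nu=\left(\frac{Np^Nm^{p-q}}{\lambda_p}\right)^{1/(p-1)}\le\left(Cp^{2N}\Lambda^{-(p-q)/2}\right)^{1/(p-1)}\le e^{-T\eta}\le1-\frac{T\eta}2 .$$
Combining this estimate with (\ref{nu}) and $|\nabla V(y)|\ge s/2$, we arrive at
$$\ell\le r+\frac{V(y)}\nu+\frac{2\eta}s\le\frac m\nu+\frac1p+\frac{2\eta}s\le1-2\eta,$$
which again contradicts (\ref{long}). \qed

{\sc Proof of Theorem~\ref{th2}~(i).}

Let $U\in\mathcal S$. By Lemma~\ref{aux} and Lemma~\ref{main}, $U^{1+\eta}\le\Lambda(\Lambda u_p+2s+\eta)$ for large $p$, so that $U\le\Lambda^2u_*+2\Lambda s$. Letting $\Lambda\searrow1$ and $s\searrow0$, we obtain
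$$U\le u_*\qquad\mbox{for all }U\in\mathcal S .$$
By Lemma~\ref{half} we may take $U=u^*$, and thus $u^*=u_*$. Proposition~\ref{basic} then shows that $u_p$ converges in $\mathcal C(\bar\Omega)$ and that its limit $u_*$ is an $\infty$-ground state with maximum one. Every such $\infty$-ground state belongs to $\mathcal S$, and therefore lies below $u_*$. \qed

\end{document}
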